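\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{obs}[subsection]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}{\mathrm{md}}
\newcommand{\tns}{\otimes}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\parskip 6pt
\parindent 0pt

\title[Asymptotically maximal determinants]{Sign matrices of asymptotically maximal determinant in every odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orrick \& Solomon construct $\pm1$ matrices of order $4k+1$ from Hadamard matrices of order $4k$. Asymptotically, their determinants reach at most $1/\sqrt2$ of Barba's upper bound. We construct, for every large $n\equiv1\pmod4$, a $\pm1$ matrix of order $n$ whose determinant is $1-O(n^{-c})$ times Barba's bound, where $c>0$ is absolute. The same construction reaches $1-O(n^{-c})$ times Ehlich's bound for every large $n\equiv3\pmod4$. This determines the maximal determinant asymptotically in all odd orders. The Hadamard conjecture is not assumed.
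\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview}
How close can a $\pm1$ matrix of odd order come to the classical upper bounds on its determinant? Write $\md(n)$ for the largest determinant of a $\pm1$ matrix of order $n$. For odd $n$, Barba \cite{Ba} proved
\[
\md(n)\le B(n):=(n-1)^{(n-1)/2}\sqrt{2n-1}\ .
\]
Brouwer's designs \cite{Br} give equality when $n=2\ell^2+2\ell+1$ and $\ell$ is an odd prime power, but these orders are sparse.

The general constructions for $n\equiv1\pmod 4$ start from a Hadamard matrix of order $n-1$. If its entries sum to $\sigma$, the maximal excess method of Farmakis \& Kounias \cite{FK} gives determinant $(n-1)^{(n-1)/2}\big(1+\sigma/(n-1)\big)$. The main theorem of Orrick \& Solomon \cite{OS} raises the summand $1$ to $2$ when the Hadamard matrix is ``3-normalized.'' Since $\sigma\le(n-1)^{3/2}$, neither method can pass $(1/\sqrt2+o(1))B(n)$. The fraction guaranteed by an arbitrary Hadamard matrix of order $n-1$ is $1/\sqrt\pi$ \cite{BO}. Without such a matrix, the bounds of Brent, Osborn \& Smith \cite{BOS} lose a factor exponential in the distance to the preceding Hadamard order. For $n\equiv3\pmod4$ Ehlich \cite{E} found a sharper upper bound $E(n)$, and \cite{BEHO} attains $0.48\,E(n)$ along an infinite family. A recent account is in \cite[\S5.2]{EKLO}.

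Here we close the gap in every large odd order. Theorem \ref{thm:main} says that, for an absolute constant $c>0$,
\[
\md(n)=\big(1-O(n^{-c})\big)\times
\begin{cases}B(n)&\text{if }n\equiv1\pmod4,\\ E(n)&\text{if }n\equiv3\pmod4.\end{cases}
\]

Our construction enlarges a small matrix while preserving its few exceptional singular values and making all the new ones nearly equal. The small matrix has a core and a thin border. To keep the border rows at $\pm1$, each column of the core must be spread evenly over its share of the columns of the large matrix. We do this in \S\ref{sec:construction}, using a nearly orthogonal matrix with prescribed columns built in \S\ref{sec:columns}. Starting matrices appear in \S\ref{sec:examples}, and in \S\ref{sec:all} two rounds of the construction reach every large odd order.

Several tools are borrowed. Lemma \ref{lem:lift} is a matrix-valued form of the difference set constructions of McFarland \cite{Mc} and Dillon \cite{Di}. The spreading step adapts Craigen's weaving \cite{C1}. We often tensor different columns with different Hadamard matrices, as in Di\c{t}\u{a} \cite{Dt}. Our starting matrices for $n\equiv1\pmod4$ are versions of Brouwer's.

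\section{Preliminaries}

\subsection*{Notation}
A \emph{sign} matrix or vector has entries $\pm1$. We regard vectors as functions on finite sets, so that characters of elementary abelian $2$-groups are sign vectors. All-ones vectors and matrices are $\one$ and $J$. Distances between matrices are taken in the Frobenius norm $\|\cdot\|$, and implied constants are absolute.

A \emph{Hadamard order} is the order of a Hadamard matrix; $1$ is allowed. A Hadamard matrix is \emph{normalized} if its first column is $\one$. By negating rows, we can make any one column of a Hadamard matrix equal to any given sign vector.

\subsection*{Bordered matrices}

\begin{definition}
A \emph{bordered matrix} with \emph{core} $W$ and \emph{border} $s\ge0$ is a square matrix
\[
G=\begin{pmatrix}W&X\\Y&0\end{pmatrix},
\]
where $W,X,Y$ are sign matrices of sizes $m\times m$, $m\times s$, $s\times m$. Let $\tau$ be a list of at most seven numbers in $[\frac12,2]$. We write $\delta_\tau(G)$ for the distance from $G/\sqrt m$ to the set of matrices whose singular values are $\tau$ together with $1$s. For empty $\tau$ we write $\delta(G)$. The same notation applies to any real square matrix, with $m$ its order unless a core is specified.

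A square sign matrix is \emph{even} if all its rows have the same product of entries, and all its columns do too.
\end{definition}

Orthogonal transformations of the rows or columns preserve $\delta_\tau$, and adding a matrix $D$ changes it by at most $\|D\|/\sqrt m$. If $G/\sqrt m$ is a direct sum, then $\delta_\tau(G)^2$ is at most the sum of the squared distances for the summands, with $\tau$ assigned to one of them.

\begin{obs}\label{obs:basic}
\textup{(a)} Let $s\le b/2$. Passing between a sign matrix of order $b$ and the bordered matrix obtained by zeroing an $s\times s$ corner changes $\delta_\tau$ by $O(s/\sqrt b)$.

\textup{(b)} If $A$ has order $m$ and $\delta(A)\le\frac12$, then any set of columns of $A/\sqrt m$ lies within $O(\delta(A))$ of an orthonormal basis for the orthogonal complement of the other columns.
\end{obs}

\begin{proof}
In (a), the change of entries and the change of scale each cost $O(s/\sqrt b)$. In (b), move the other columns by at most $\delta(A)$ to an orthonormal basis of their span. In suitable coordinates the matrix is then $\left(\begin{smallmatrix}I&U\\0&V\end{smallmatrix}\right)$. Its Gram matrix shows that $\|U\|$ and $\|V^TV-I\|$ are $O(\delta(A))$.
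\end{proof}

If $k+r$ is a Hadamard order and $r\le k$, part (a) gives a bordered matrix $S(k,r)$ with core order $k$, border $r$, and $\delta=O(r/\sqrt k)$.

\subsection*{Maximal determinants}
Let $\tau_1=(\sqrt2)$, and let $\tau_3$ consist of six copies of $\sqrt{11/7}$ and one of $\sqrt{4/7}$. Put $c_\tau=\prod_{t\in\tau}t\,e^{(1-t^2)/2}$, so that
\[
c_{\tau_1}=\sqrt{2/e}\ ,\qquad c_{\tau_3}=2\cdot11^3\,7^{-7/2}e^{-3/2}\ .
\]
For $n\equiv3\pmod4$ and $n\ge63$, Ehlich's bound \cite{E} is
\[
\md(n)^2\le E(n)^2:=\det\big((n-3)I-J+4D\big),
\]
where $D$ is a direct sum of seven all-ones blocks of orders as equal as possible. The eigenvalues here are $n-3$ with multiplicity $n-7$, six of size $11n/7+O(1)$, and one of size $4n/7+O(1)$. Hence
\begin{equation}\label{eqn:upper}
B(n)=\big(c_{\tau_1}+O(1/n)\big)n^{n/2},\qquad E(n)=\big(c_{\tau_3}+O(1/n)\big)n^{n/2}.
\end{equation}

\begin{lem}\label{lem:det}
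If $M$ is a sign matrix of order $n$ and $\delta_\tau(M)\le\frac14$, then $|\det M|=\big(c_\tau+O(\delta_\tau(M))\big)n^{n/2}$.
\end{lem}

\begin{proof}
The singular values $\sigma_i$ of $M/\sqrt n$ satisfy $\sum\sigma_i^2=n$. So $\log(|\det M|/n^{n/2})=\sum f(\sigma_i)$, where $f(\sigma)=\log\sigma+(1-\sigma^2)/2$. By Mirsky's inequality \cite{Mi}, the $\sigma_i$, suitably ordered, lie within Euclidean distance $\delta_\tau(M)$ of $(\tau,1,\dots,1)$. Now use $f(1)=f'(1)=0$.
\end{proof}

\subsection*{Hadamard matrices}
The next lemma is known. It combines Craigen's method \cite{C2} with a greedy expansion; see Young \cite[\S3]{Y} and the work of Mark and Kolpakov cited there. We include a short proof.

\begin{lem}\label{lem:K}
There is a nondecreasing function $K(n)=n^{o(1)}$, whose values are powers of two and at least $8$, such that every multiple of $K(n)$ up to $n$ is a Hadamard order.
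\end{lem}

\begin{proof}
A Golay pair of length $l$ consists of polynomials $a,b$ of degree $l-1$ with coefficients $\pm1$ and $a(z)a(z^{-1})+b(z)b(z^{-1})=2l$. Such pairs exist for all $l=2^i10^{i'}$ \cite{T}. Since $\log_2 10$ is irrational, the ratio of consecutive lengths of this form tends to $1$. The greedy algorithm therefore writes each $j\le n$ as a sum $l_1+\dots+l_g$ of such lengths, with $g=o(\log n)$ uniformly in $j$. Hadamard orders can be doubled, so it suffices to construct order $8\cdot4^gj$.

Let $z$ be the cyclic shift of order $4j$. Put $A_i=z^{o_i}a_i(z^2)$ and $B_i=z^{o_i}b_i(z^2)$, where $a_i,b_i$ is a pair of length $l_i$ and $o_i=1+2(l_1+\dots+l_{i-1})$. Let $X_{i1},\dots,X_{i4}$ be $A_i\pm A_i^T$ and $B_i\pm B_i^T$. Then $\sum X_{it}X_{it}^T=8jI$. For each $t$, every odd power of $z$ occurs in exactly one $X_{it}$.

Tensor products of real $2\times2$ Pauli matrices give $4g$ anticommuting signed permutation matrices of order $4^g$, half symmetric and half skew. Name them $C_{it}$ so that $C_{it}$ is symmetric exactly when $X_{it}$ is. Let $P_1,\dots,P_4$ be the regular representation of $\F_2^2$. The summands of $T=\sum C_{it}\tns P_t\tns X_{it}$ are symmetric and anticommute, so $TT^T=8jI$. Keep the rows of even cyclic index and the columns of odd cyclic index. Every $4^g\times4^g$ block of this submatrix is a signed permutation matrix. Multiplying each block on the right by one Hadamard matrix of order $4^g$ finishes the proof.
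\end{proof}

\begin{lem}\label{lem:sum}
An even sign matrix $W$ of Hadamard order $m\ge4$ is the sum of an odd number, at most $14m^2$, of Hadamard matrices.
\end{lem}

\begin{proof}
Start with a Hadamard matrix, apply a row operation, a column operation, and both, and take the alternating sum of the four matrices. If the operations negate row $i$ and column $j$, the sum is $\pm4e_ie_j^T$. If they swap rows $1,i$ and columns $1,j$, and the four entries where these cross have product $-1$, the sum is $\pm2(e_i-e_1)(e_j-e_1)^T$. Permuting the Hadamard matrix arranges this product, and negating it changes the sign of the sum.

Any Hadamard matrix $H$ of order $m$ is even, since two rows or two columns differ in $m/2$ places. After negating a row or a column or both, it has the same row and column products as $W$. Then $(W-H)/2$ has even row and column sums. Subtract $2(e_i-e_1)(e_j-e_1)^T$ from $W-H$ for each $i,j>1$ with $W_{ij}\ne H_{ij}$. The result is divisible by $4$, and the absolute values of its entries total at most $10m^2$. We thus need at most $1+4(m-1)^2+10m^2$ summands, and their number is odd.
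\end{proof}

\subsection*{Lifting}
Let $q\ge2$ be a power of two, and let $V_0,\dots,V_q$ be the lines through the origin in $V=\F_q^2$. Define $N_d(g,g')=1$ if $g+g'\in V_d$, and $N_d(g,g')=0$ otherwise.

\begin{lem}[Lifting]\label{lem:lift}
Let $G,G_0,\dots,G_q$ be bordered matrices with borders $s,s_0,\dots,s_q$ and cores $W,B_0,\dots,B_q$ of the same order. Suppose $W=\sum B_d$. Then there is a bordered matrix $G'$ with core $\sum B_d\tns N_d$ and border $s+(q-1)\sum s_d$ such that
\[
\delta_\tau(G')^2\le\delta_\tau(G)^2+(q-1)\sum\delta(G_d)^2 .
\]
If $q\ge4$, every row and column of its core has product $1$.
\end{lem}

We call $G'$ the \emph{lift of $G$ by $G_0,\dots,G_q$}.

\begin{proof}
A nontrivial character $\chi$ of $V$ is trivial on exactly one $V_d$; put $G_\chi=G_d$. For trivial $\chi$ put $G_\chi=G$. Call the blocks of this matrix $B_\chi,X_\chi,Y_\chi$. An orthogonal transformation of the core rows turns $q\bigoplus_\chi G_\chi$ into a matrix with core columns $B_\chi\tns\chi$ and border columns $X_\chi\tns\chi$. The border rows belonging to $\chi$ equal $qY_\chi$ under $B_\chi\tns\chi$ and vanish elsewhere.

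For each $j$, we now \emph{mix} the $q^2$ core columns $f_{j,\chi}$ that come from the $j$th columns of the $B_\chi$. That is, we replace them by $q^{-1}\sum_\chi\chi(g')f_{j,\chi}$, for $g'\in V$. This is an orthogonal transformation. The border rows become $Y_\chi\tns\chi^T$. Since $W=\sum B_d$, the $(g,g')$ block of the core becomes
\[
\frac1q\sum_dB_d\sum_{\chi|_{V_d}=1}\chi(g+g')=\sum_dN_d(g,g')B_d .
\]
This is $W$ if $g=g'$, and a single $B_d$ otherwise.

Finally, if $4\mid q$ and $q+1$ signs sum to $\pm1$, their product equals their sum. So the entrywise product of $W$ and $q-1$ copies of each $B_d$ is $J$.
\end{proof}

\begin{lem}\label{lem:grow}
Let $L$ be a real matrix of Hadamard order $k$ with $\delta(L)\le1$. Mark $h$ of its columns, and suppose the others are sign vectors. Let $z$ and $zk+s$ be Hadamard orders, $0\le s\le zk$, and let $\chi$ be a nontrivial character of $\F_2^2$. Then there is a matrix $L'$ of order $4zk+2s$ with
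\[
\delta(L')^2=O\big(\delta(L)^2+s(s+h)/(zk)\big)
\]
and the following columns. For each marked $f$, it contains $f\tns\one_z\tns\one_4$ and $f\tns\one_z\tns\chi$, each followed by $2s$ zeros. All its other columns are sign vectors.
\end{lem}

\begin{proof}
Take the columns of $L\tns\one_z$, together with the tensor products of the columns of a Hadamard matrix of order $k$ with the nonconstant columns of a normalized one of order $z$. The resulting matrix $L_1$ has $\delta(L_1)\le\delta(L)$. With $S=S(zk,s)$, follow the construction of the lift of $L_1$ by $L_1,S,-S$, but leave the marked columns unmixed. Overwrite with $1$s the corner, and the border entries of the $2h$ unmixed columns coming from $\pm S$. This changes $O(s(s+h))$ entries by $O(1)$ each. The change of scale costs $O(s/\sqrt{zk})$.
\end{proof}

\section{Prescribed columns}\label{sec:columns}

In this section $K\ge8$ is a power of two, and every multiple of $K$ that we use is assumed to be a Hadamard order. None exceeds the number $uv$ in Proposition \ref{prop:L}. Let $q\ge2K$ be a power of two, let $m<q$, and let $\ell$ be a prime larger than a sufficiently high fixed power of $q$. The symbol $\lesssim$ means $\le$ up to a factor $q^{O(1)}$.

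Let $Z$ be the ring $\F_q\times\F_\ell$. Fix elements $\lambda_c=(\lambda_c',\lambda_c'')\in Z$, $1\le c\le m$, with invertible differences, and a normalized Hadamard matrix $H_Z$ with rows indexed by $Z$.

\begin{lem}\label{lem:net}
There is a sign matrix $L_0$ of order $k_0=2q^4(\ell^2+1)$ with $\delta(L_0)^2\lesssim1/\ell$ and the following property. All but $2q^4$ of its rows carry labels $(x,y)\in Z^2$, each label equally often. On these rows, its columns include $\one$ and the functions $h(x-\lambda_cy)$, for all $c$ and all nonconstant columns $h$ of $H_Z$.
\end{lem}

\begin{proof}
Let $\Delta=\F_q^3\times\F_2$, with coordinates $(x',y',z,e)$, and let $\F_\ell^2$ have coordinates $(x'',y'')$. Index the rows by $\F_q\times\Delta\times(\F_\ell^2\cup\{\infty\})$. The finite rows get the labels $x=(x',x'')$, $y=(y',y'')$.

Let $\varphi_1,\dots,\varphi_m$ be distinct nontrivial characters of the first factor $\F_q$. Let $\eta_1,\dots,\eta_m$ be distinct nontrivial characters of $\Delta$ depending only on $z$. Let $\cX_c$ be the group of characters of $\Delta$ depending only on $x'-\lambda'_cy'$. In tensor products, a set of characters stands for its span.

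Number the directions of $\F_\ell^2$ by $0,\dots,\ell$, so that $y''$ is constant in direction $0$ and $x''-\lambda_c''y''$ is constant in direction $c$. Let $E_d$ be the space of functions with sum zero that are constant in direction $d$. Then $\R^{\ell^2}$ is the orthogonal sum of $\R\one$ and the $E_d$. Define $M_d(g,g')=1$ if $g,g'$ lie on a common line of direction $d$, and $0$ otherwise. This matrix acts as $\ell$ on $\R\one\oplus E_d$ and kills the other $E_{d'}$.

\emph{The main block.} Let $A$ be the character table of $\Delta$, with its columns regarded as functions on $\F_q\times\Delta$. For each $c$ consider two replacements of columns:
\[
\eta_c\chi\mapsto\varphi_c\eta_c\chi\qquad\text{and}\qquad\chi\mapsto\eta_c\chi\qquad(\chi\in\cX_c).
\]
Let $B_c$ result from making both, and $A_c$ from making only the second. Let $-B_0$ result from making the first for all $c$. Then
\[
B_0+\sum_cB_c+A-\sum_cA_c=0 .
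\]
As a square matrix on $\Delta$, each $A_c$ is even. Expand each $-A_c$ by Lemma \ref{lem:sum}. The identity then has an even number of terms, and this number is $\lesssim1$. Pad it with pairs $A,-A$ to get $B_0+\dots+B_\ell=0$.

Let $\Omega$ be a skew signed permutation matrix of order $|\Delta|$. Define a sign matrix $\Pi$, whose finite and infinite rows are respectively
\[
\sum_dB_d\tns M_d+A\Omega\tns I\qquad\text{and}\qquad A\tns\one^T .
\]
On $\R^{|\Delta|}\tns E_d$ it acts as $(\ell B_d+A\Omega)\tns I$. If $B_d=\pm A$, this is exactly $\sqrt{k_0}$ times an isometry, because $\Omega$ is skew. In each of the $\lesssim1$ other directions, dropping $A\Omega$ changes $\Pi/\sqrt{k_0}$ by squared norm at most $|\Delta|/\ell$. Also, $\Pi$ maps $a\tns\one$ to $A\Omega a\tns\one+\ell^2Aa\tns e_\infty$. Hence $\Pi/\sqrt{k_0}$ is within squared distance $\lesssim1/\ell$ of an orthonormal basis for
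\[
\bigoplus_d\big(\mathrm{span}\,B_d\tns E_d\big)\ \oplus\ \big(\mathrm{span}\,A\tns e_\infty\big).
\]
The orthogonal complement of this space splits according to the characters $\varphi$ of the first factor $\F_q$. For each piece we give sign vectors which, divided by $\sqrt{k_0}$, are within squared distance $\lesssim1/\ell$ of an orthonormal basis. If $\varphi\notin\{1,\varphi_1,\dots,\varphi_m\}$, a Hadamard matrix of order $2q^3(\ell^2+1)$ does this.

\emph{The piece $\varphi=1$.} This piece is
\[
\bigoplus_c(\cX_c\tns E_c)\oplus\bigoplus_c(\eta_c\cX_c\tns E_0)\oplus(\R^\Delta\tns\one).
\]
It has an orthogonal basis of functions that are $\pm1$ on the finite rows and zero on the rest. Take $\one$; the functions $h(x-\lambda_cy)$ with $h\ne\one$; the functions $\eta_c\,h(x'-\lambda_c'y',\,y'')$ for all columns $h$ of $H_Z$; and the characters of $\Delta$ lying in no $\cX_c$ or $\eta_c\cX_c$. There are $\lesssim\ell$ of these. Filling their infinite rows with $1$s therefore costs squared distance $\lesssim1/\ell$.

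\emph{The piece $\varphi=\varphi_c$.} After multiplying the rows by $\eta_c$, we need the complement of $\cX_c\tns(E_0\oplus E_c)$ among functions on $\Delta\times(\F_\ell^2\cup\{\infty\})$. Split the additive coordinate $x'-\lambda_c'y'$ as $(a_0,a_1)$ with $a_0\in\F_2$, and put $\xi=x''-\lambda_c''y''$. On the $k=q^3\ell^2/2$ points $(a_1,y',\xi,z,y'')$, consider the sign vectors
\[
\alpha(a_1)h(y',\xi)h'(z,y''),\qquad\beta(y')g(a_1,\xi),\qquad\beta(z)g(a_1,y''),\qquad\alpha(a_1).
\]
Here $\alpha$ is any character, $\beta$ is a nontrivial character, $h,h'$ are nonconstant columns of $H_Z$, and $g$ is a column of a Hadamard matrix of order $q\ell/2$. These $k-q(\ell-1)$ vectors are orthogonal to each other and to $\R^{q/2}\tns(E_0\oplus E_c)$. Adjoin an orthogonal basis of that space, with lengths $\sqrt k$, as marked columns.

Apply Lemma \ref{lem:grow}, with its parameters $z$ and $s$ equal to $1$ and $q^3$. Use $(a_0,e)$ as coordinates on $\F_2^2$, and $\chi=(-1)^{a_0}$. We get a matrix of order $2q^3(\ell^2+1)$ with $\delta^2\lesssim1/\ell$. The $2q(\ell-1)$ columns ending in zeros span $\cX_c\tns(E_0\oplus E_c)$. By Observation \ref{obs:basic}(b), the remaining columns are the sign vectors we need.
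\end{proof}

A \emph{signed partition} is a $uv\times u$ matrix with exactly one nonzero entry, $\pm1$, in each row, and $v$ nonzero entries in each column.

\begin{prop}\label{prop:L}
Let $w\ge\ell^7$ be a power of two and $u=wq\ell$. Let $v$ be a multiple of $q^2$ with $u\le v\le2u$. Suppose
\[
|u/v-a/b|\le2\ell^{-1.2}\quad\text{for some integers }0\le a\le b\le2\ell^{0.8},\ b\ge1 .
\]
Then there are a sign matrix $L$ of order $uv$, a normalized Hadamard matrix $H_u$ of order $u$, and signed partitions $P_1,\dots,P_m$ such that:
\begin{enumerate}
\item $\delta(L)^2\lesssim\ell^{-0.2}$;
\item each $P_c$ has at most $u(v-u)$ negative entries;
\item $\one$ and the vectors $P_ch$, for all $c$ and all nonconstant columns $h$ of $H_u$, are distinct columns of $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F=\F_w$. Choose an additive subgroup $F_0$ of order $q$, and distinct $\mu_1,\dots,\mu_m\in F_0$. Take a set $\cY$ of $v$ points. We give each $y\in\cY$ a label $(\phi_y,\psi_y)\in F\times Z$ and a character $\kappa_y$ of $F_0$. The first $u$ points carry each label once, and have $\kappa_y=1$. The others form groups of $q$. Each group carries all $q$ characters and has one common label $(0,\psi)$. The values $\psi$ are distributed over $Z$ as evenly as possible.

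Index the rows by $F\times Z\times\cY$. Row $(x_0,x,y)$ of $P_c$ has the entry $\kappa_y(\mu_c)$ in column $(x_0+\mu_c\phi_y,\ x-\lambda_c\psi_y)$. This gives (2). Let $H_u$ have columns $\theta\tns h$, with $\theta$ a character of $F$ and $h$ a column of $H_Z$. Then $P_c(\theta\tns h)$ is $\theta(x_0)$ times
\begin{equation}\label{eqn:fn}
\theta(\mu_c\phi_y)\,\kappa_y(\mu_c)\,h(x-\lambda_c\psi_y).
\end{equation}
For each $\theta$ we find a square sign matrix $L_\theta$, with rows $Z\times\cY$, containing the functions \eqref{eqn:fn}. When $\theta$ and $h$ are both trivial we require the single column $\one$ instead. The blocks $\theta\tns L_\theta$ then form $L$, and $\delta(L)^2\le\sum\delta(L_\theta)^2$.

Suppose $\theta\ne1$. The map $\mu\mapsto\theta(\mu\phi_y)\kappa_y(\mu)$ is a character $\kappa$ of $F_0$. Among the points with a given $\psi_y$, each $\kappa$ occurs equally often. So we may write $y=(\kappa,y_1)$, where $y_1$ takes $v/q$ values and determines $\psi_y$. Put $\lambda(\mu_c)=\lambda_c$, and $\lambda(\mu)=0$ for the other $\mu\in F_0$. The functions
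\[
\kappa(\mu)\,h\big(x-\lambda(\mu)\psi_y\big)\,h'(y_1),
\]
with $h'$ a column of a normalized Hadamard matrix of order $v/q$, form a Hadamard matrix $L_\theta$ as required.

Now let $\theta=1$. Make a list of $qb$ characters $\kappa$ of $F_0$, consisting of $qa$ copies of the trivial one and a further $b-a$ copies of each of the $q$. Tensor each column of $L_0$ with a Hadamard matrix whose rows are indexed by this list. For the columns $h(x-\lambda_cy)$, use one containing the column $\kappa\mapsto\kappa(\mu_c)$; for the rest, use a normalized one. The result has order $k=qbk_0\lesssim\ell^{2.8}$, and $\delta^2\le qb\,\delta(L_0)^2\lesssim\ell^{-0.2}$.

Mark its $\lesssim\ell$ columns $\one$ and $\kappa(\mu_c)h(x-\lambda_cy)$, $h\neq\one$. Write $q\ell v=4zk+2s$, with $K\mid z$ and $0\le s<2Kk$. Then $K\mid s$ as well. Apply Lemma \ref{lem:grow} and replace the zeros by $1$s. Since $v\ge\ell^8$, we obtain a sign matrix of order $q\ell v$ with $\delta^2\lesssim\ell^{-0.2}$.

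All but a fraction $O(\ell^{-2})$ of its rows inherit labels $(x,y,\kappa)$. On these rows $(x,y)$ is uniform, and $\kappa$ is independently trivial with weight $a/b$ and uniform with weight $1-a/b$. The triples $(x,\psi_y,\kappa_y)$ on $Z\times\cY$ have the same distribution with $u/v$ in place of $a/b$, up to a total rounding error $\lesssim\ell/v$. We can therefore identify the rows with $Z\times\cY$ so that the labels agree outside a fraction $O(\ell^{-1.2})$. Correct the $\lesssim\ell$ required columns on those rows. This costs squared distance $\lesssim\ell^{-0.2}$ and gives $L_1$.
\end{proof}

\section{A construction}\label{sec:construction}

Fix a sufficiently small absolute constant $\gamma>0$. Let $n$ be large, $K=K(n)$, and let $q$ be the power of two in $[n^\gamma,2n^\gamma)$. Call a bordered matrix $G$ \emph{admissible for $n$} if its core $W$ is even, the order $m$ of $W$ is a Hadamard order, and its border $s$ satisfies
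\[
4\le m\le n^{\gamma/3},\qquad s\le m,\qquad s\equiv n\pmod{2K}.
\]
From such a $G$ we shall construct a sign matrix $\Gamma_n(G)$ of order $n$.

\subsection*{Choosing the dimensions}
We use two facts about the von Mangoldt function $\Lambda$. First, $\sum_{y-h<j\le y}\Lambda(j)\sim h$ for $y^{2/3}\le h\le y/2$ \cite{Hu}. Second, by Granville \& Ramar\'e \cite[Theorem 9]{GR}, there is an absolute $c_0>0$ such that
\begin{equation}\label{eqn:GR}
\sum_{j\in I}\Lambda(j)e^{2\pi ix/j}=O(y^{1-c_0})
\end{equation}
for all intervals $I\subset(y/2,y]$ and all $x\in[y^{10},y^{12}]$.

\begin{lem}\label{lem:dims}
There are $\ell\asymp n^{1/20}$ and $w,u,v$ satisfying the hypotheses of Proposition \ref{prop:L}, with $v\le(1+q^{-4})u$, such that $R:=n-s-64mq^6uv$ satisfies $n^{1/3}\le R=O(\sqrt n/q)$.
\end{lem}

\begin{proof}
Put $C=64mq^6\le q^8$. Choose the power of two $w$ so that $y=\sqrt{n/C}/(wq)$ lies in $[n^{1/20},2n^{1/20})$. Put
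\[
x=\frac{n-2n^{1/3}}{Cwq^3},\qquad I=\Big(\big(1-\tfrac13q^{-4}\big)y,\ \big(1-\tfrac16q^{-4}\big)y\Big].
\]
For small $\gamma$ we have $w\ge y^7$, and $y^{10}\le hx\le y^{12}$ for $1\le h\le q^8$. The Erd\H{o}s--Tur\'an inequality and \eqref{eqn:GR} give
\[
\sum_{j\in I,\ \{x/j\}\le q^{-7}}\Lambda(j)=\big(q^{-7}+O(q^{-8})\big)\sum_{j\in I}\Lambda(j)+O(y^{1-c_0}\log q)\gg q^{-11}y .
\]
So more than $y^{0.9}$ primes $\ell\in I$ have fractional part $\{x/\ell\}\le q^{-7}$.

For each of them, Dirichlet's theorem gives $0\le a\le b\le y^{0.8}$ with $|(\ell/y)^2-a/b|\le1/(by^{0.8})$. A given fraction serves $O(1+y^{0.2}/b)$ values of $\ell$, so only $O(y^{0.8})$ values have $b\le y^{0.4}$. Choose a prime with $b>y^{0.4}$, and set $u=wq\ell$ and $v=q^2\lfloor x/\ell\rfloor$. Then
\[
R=2n^{1/3}-s+Cwq^3\ell\{x/\ell\},\qquad Cwq^3\ell\le q^6\sqrt n .
\]
This gives the bounds on $R$. It follows that $u/v=(\ell/y)^2+O(n^{-1/2})$, which gives the other claims.
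\end{proof}

Take $L,H_u,P_c$ from Proposition \ref{prop:L}. Since $\gamma$ is small, $\delta(L)\le q^{-3}$. Put $k=mq^2uv$ and $Q=2q$, and fix a Hadamard matrix $H_k$ of order $k$.

\subsection*{Constructing $\Gamma_n(G)$}

\begin{description}
\item[Step 1]
By Lemma \ref{lem:sum}, padding with cancelling pairs, write $W=B_0+\dots+B_q$ with each $B_d$ Hadamard. In the notation of Lemma \ref{lem:lift}, let $a_{c,\chi}$ be the $c$th column of $B_\chi\tns\chi$. Write $a_c$ when $\chi$ is trivial. The $a_{c,\chi}$ with $\chi\ne1$ form an orthogonal basis of $(\R^m\tns\one)^\perp$. For each $c$, mixing the $q^2$ vectors $a_{c,\chi}$ gives a second orthogonal basis $\mathcal A_c$ of their span. It consists of sign vectors, each having inner product $mq$ with $a_c$.
\medskip

\item[Step 2]
Let $D_c$ be a Hadamard matrix with the same $c$th column as $W$. For an $m\times m$ matrix $B$, let $T(B)$ be the matrix of order $k$ with the following columns:
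\begin{enumerate}
\item[(i)] those of $B\tns\one_{q^2}\tns\one_{uv}$;
\item[(ii)] for each column $f\ne\one$ of $L$, those of $D_c\tns\one_{q^2}\tns f$ if $f$ is one of the $P_ch$, and those of $D_1\tns\one_{q^2}\tns f$ otherwise;
\item[(iii)] all $a_{c,\chi}\tns f$, with $\chi\ne1$ and $f$ a column of a fixed Hadamard matrix of order $uv$.
\end{enumerate}
The $c$th \emph{strip} consists of $a_c\tns\one$, the $u-1$ columns $a_c\tns P_ch$, and the columns (iii) with this $c$. It is the same in $T(W)$ and in $T(D_c)$. It has $ue$ columns, where $e=1+(q^2-1)v$.
\medskip

\item[Step 3]
Fix $c$, and let $p_1,\dots,p_u$ be the columns of $P_c$. Extend each $p_i$ to a Hadamard matrix on its support, by $v-1$ further columns $p$. We get $q^2$ \emph{heavy} vectors $a\tns p_i$ with $a\in\mathcal A_c$, and $(q^2-1)(v-1)$ \emph{light} vectors $a_{c,\chi}\tns p$ with $\chi\ne1$. List them as $b_{i,1},\dots,b_{i,e}$, with the heavy ones in positions $(i-1)q^2+1,\dots,iq^2$ modulo $e$. To \emph{weave} the $c$th strip is to replace it by the $ue$ sign vectors
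\[
\pm\sum_{i=1}^uh(i)\,b_{i,j}\qquad(1\le j\le e,\ \ h\text{ a column of }H_u).
\]
Call such a column \emph{good} if exactly one summand is heavy, and in that case choose the sign so that this summand has coefficient $+1$. Let $W^*$ be $T(W)$ with all strips woven, and let $T_c$ be $T(D_c)$ with its $c$th strip woven.
\medskip

\item[Step 4]
Let $X,Y$ be the border blocks of $G$. Border $W^*$ with the columns $X\tns\one\tns\one$ and with $s$ rows, the $i$th of which equals $Y_{ic}$ throughout strip $c$ and $1$ outside the strips. Call the result $G^*$.
\medskip

\item[Step 5]
Both $q$ and $n-s$ are multiples of $2K$, so $R$ is too. Since $2Q(Q-1)$ and $2Q-1$ are coprime, we can write
\begin{equation}\label{eqn:R}
R=4Q(Q-1)r_1+2(2Q-1)r_2,
\end{equation}
with $r_1,r_2$ nonnegative multiples of $K$ and $r_1<2QK$. As $T(B)$ is affine in $B$,
\[
W^*=\sum_{d=0}^q(-1)^dT\big((-1)^dB_d\big)+\sum_{c=1}^m\big(T_c-T(D_c)\big).
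\]
Pad this with pairs $\pm H_k$ to a sum $U_0+\dots+U_{Q-2}$ of sign matrices. Put $S_1=S(k,r_1)$. Let $G'$ be the lift of $G^*$ by $U_0,\dots,U_{Q-2},S_1,-S_1$.
\medskip

\item[Step 6]
Let $G_0'$ be the lift of $H_k$ by the matrices $(-1)^dH_k$, $0\le d\le Q-2$, and $S_1,-S_1$. For a sign matrix $U$ of order $k$, let $U^{[d]}$ be its lift by $U$ itself in place $d$ and a fixed sequence of cancelling pairs $\pm H_k$ in the other $Q$ places. The formula for the core of a lift gives
\[
\mathrm{core}\,G'=\mathrm{core}\,G_0'+\sum_{d=0}^{Q-2}\Big(U_d^{[d]}-\big((-1)^dH_k\big)^{[d]}\Big).
\]
Lift $G'$ by these $2Q-1$ terms and the pair $\pm S_2$, where $S_2=S(kQ^2,r_2)$. Fill the corner with $1$s to obtain $\Gamma_n(G)$.
\end{description}

\begin{thm}\label{thm:construction}
If $n$ is large and $G$ is admissible for $n$, then $\Gamma_n(G)$ is a sign matrix of order $n$, and
\[
\delta_\tau\big(\Gamma_n(G)\big)\le\delta_\tau(G)+O(n^{-\gamma/2}).
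\]
Moreover, $\Gamma_n(G)$ has an even submatrix of order $n-t$ for every $t\equiv n\pmod4$ with $n^{1/4}\le t\le n^{1/3}$.
\end{thm}

\begin{proof}
The last lift has core order $4Q^4k=64mq^6uv$. Its border is
\[
s+2(Q-1)r_1+(2Q-1)\big(2(Q-1)r_1+2r_2\big)=s+R
\]
by \eqref{eqn:R}. So the order is $n$.

To estimate $\delta_\tau(G^*)$, first border $T(W)$ with the columns $X\tns\one\tns\one$, and with real rows equal to $q\sqrt{uv}\,Y$ under the columns (i) and zero elsewhere. Divide by $\sqrt k$. The columns (iii) split off as an orthogonal summand. Up to orthogonal changes of coordinates, the rest is
\[
\Big(\big(I_m\tns L/\sqrt{uv}\big)\oplus I_s\Big)\cdot\big(G/\sqrt m\oplus O\big),
\]
where $O$ is a direct sum of the orthogonal matrices $D_c/\sqrt m$. The second factor has operator norm at most $2\sqrt m$. Replacing $L/\sqrt{uv}$ by the nearest orthogonal matrix shows that our bordered $T(W)$ has
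\[
\delta_\tau\le\delta_\tau(G)+2m\,\delta(L)=\delta_\tau(G)+O(q^{-2}).
\]
In the same way, $\delta(T(B))=O(q^{-2})$ for every Hadamard matrix $B$ of order $m$.

Next replace the column $a_c\tns\one$ by $\xi_c=a_c\tns P_c\one$. At most $kq^{-4}$ entries change, at a cost of at most $2q^{-2}$. The $c$th strip is now an orthogonal basis for the span of the $a_c\tns p_i$ and the spaces $a_{c,\chi}\tns\R^{uv}$, $\chi\ne1$. The woven columns form another orthogonal basis of this space, with the same lengths. Thus weaving is now an orthogonal transformation of the strip, and $\delta(T_c)=O(q^{-2})$.

Apply these transformations to the real border rows too. A light vector is orthogonal to $\xi_c$, while a heavy vector has inner product $mqv$ with it. So $\xi_c$ has coefficient $mqv/k=1/(qu)$ in each good column of strip $c$. The $i$th border row therefore acquires the entry $\sqrt{v/u}\,Y_{ic}$ there.

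Since $uq^2-e<u$, at least $u(q^2-2)$ positions $j$ receive exactly one heavy vector. The number of good columns is thus at least $mu^2(q^2-2)\ge k(1-3q^{-2})$. Each real border row has squared length $k$, so its other entries have squared length at most $3kq^{-2}$. It therefore lies within $O(\sqrt k/q)$ of the sign row of Step 4. As $s\le m\le\sqrt q$, we conclude that
\[
\delta_\tau(G^*)\le\delta_\tau(G)+O(q^{-1/2}),\qquad\delta(U_d)=O(q^{-2}).
\]

Now apply Lemma \ref{lem:lift}. We have $\delta(S_1)^2=O(r_1^2/k)=O(q^{-4})$. So the first lift adds $O(q^{-2})$ to $\delta_\tau^2$, and each of the $2Q-1$ terms in Step 6 has $\delta^2=O(q^{-3})$. Also
\[
\delta(S_2)^2=O\big(r_2^2/(kQ^2)\big)=O(R^2/n)=O(q^{-2}).
\]
Hence the second lift adds $O(1/q)$ to $\delta_\tau^2$. Filling the corner costs $O((s+R)/\sqrt n)=O(1/q)$. This proves the estimate.

Finally, consider the $2(2Q-1)r_2$ border rows coming from $\pm S_2$. On the core they have the form $\pm y\tns\chi^T$, where $y$ is one of $r_2$ rows, $\chi$ is one of $2(2Q-1)$ characters, and the sign depends only on $\chi$. The entries of each such row have product $1$. Pairing the $y$'s and pairing the $\chi$'s divides these rows into quadruples, each with entrywise product $\one$. The same holds for the border columns.

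All rows and columns of the core have product $1$, and the corner consists of $1$s. Adjoining equally many row and column quadruples to the core therefore gives an even matrix. The number $t$ of rows left out runs in steps of $4$ from $s+R\ge n^{1/3}$ down to $s+4Q(Q-1)r_1\le n^{1/4}$, and is congruent to $n$ modulo $4$.
\end{proof}

\section{Examples}\label{sec:examples}

To use Theorem \ref{thm:construction} we need starting matrices with even cores.

\subsection*{The case $n\equiv3\pmod4$}

\begin{prop}\label{prop:seed3}
There is a bordered matrix $G$ with an even core of order $28$, border $3$, and $\delta_{\tau_3}(G)=0$.
\end{prop}

\begin{proof}
Let $A$ be the circulant with first row $(0,1,1,-1,1,-1,-1)$. Then $A^T=-A$ and $AA^T=7I-J$. Put
\[
W=I_7\tns J_4+A\tns(J_4-2I_4).
\]
This sign matrix is even, because cyclic shifts in the two factors preserve it and act transitively on its rows and on its columns.

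On $\R^7\tns\one$ it acts as $4I+2A$, with squared singular values $44$ (six times) and $16$. On $\R^7\tns\one^\perp$ it acts as $-2A\tns I$, with squared singular values $28$, apart from its kernel $\one\tns\one^\perp$. This is also the kernel of $W^T$. Let $X$ have columns $\one_7\tns\chi$, for the three nontrivial characters $\chi$ of $\F_2^2$, and let $Y=X^T$. The border replaces the three zero singular values by six equal to $\sqrt{28}$.
\end{proof}

\subsection*{The case $n\equiv1\pmod4$}
We use the freedom in Brouwer's construction \cite{Br} to arrange an even core.

\begin{prop}\label{prop:seed1}
Let $K\ge8$ be a power of two. Let $\ell\equiv-1\pmod{4K}$ be a prime such that $(\ell+1)/4$ is a Hadamard order. Then there is a bordered matrix $G$ with an even core of order $2\ell(\ell+1)-K$, border $K+1$, and $\delta_{\tau_1}(G)=O(K/\ell)$.
\end{prop}

\begin{proof}
Tensor a Hadamard matrix of order $(\ell+1)/4$ with the character table of $\F_2^2$. We may arrange that the result $H$, indexed by $0,\dots,\ell$, has row $0$ and column $0$ equal to $\one$. Each quadruple $4j,\dots,4j+3$ of its rows, or of its columns, has entrywise product $\one$. Let $H'$ be $H$ without row $0$.

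Let $C$ be Paley's conference matrix \cite{P}, indexed by $0,\dots,\ell$. It has zero diagonal, entries $\pm1$ elsewhere, and $CC^T=\ell I$. Negate columns so that $C_{01}=-1$ and $C_{0j}=1$ for $j>1$.

Number the directions of $\F_\ell^2$ by $0,\dots,\ell$. Fix a triangle $z_1z_2z_3$, and let $i_t$ be the direction of the side opposite $z_t$. Number the lines in each direction by $1,\dots,\ell$, and write $\pi_i(z)$ for the number of the line through $z$ in direction $i$. We can do this so that $\pi_i(z_t)=t$ whenever $i=i_t$ or $i\notin\{i_1,i_2,i_3\}$.

Define matrices with rows $(i,x)$, where $0\le i\le\ell$ and $1\le x\le\ell$, by
\[
A_\pm=\pm C\tns H'+I\tns J_{\ell\times(\ell+1)},\qquad M_{(i,x),z}=-H_{x,\pi_i(z)}\quad(z\in\F_\ell^2).
\]
Orthogonality of the rows of $H$ gives
\begin{align*}
A_\pm A_\pm^T&=\ell(\ell+1)I+(\ell+1)I\tns J,\\
A_+A_-^T&=-\ell(\ell+1)I+(\ell+1)I\tns J,\\
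MM^T&=\ell(\ell+1)I-(\ell+1)I\tns J+J .
\end{align*}
The rows of $A_\pm$ sum to $\ell+1$, and those of $M$ to $\ell$. Hence the sign matrix
\[
N=\begin{pmatrix}A_+&M\\A_-&M\\\one^T&-\one^T\end{pmatrix}
\]
of order $2\ell(\ell+1)+1$ satisfies $NN^T=2\ell(\ell+1)I+J$. So $\delta_{\tau_1}(N)=O(1/\ell)$. All its row and column sums are $2\ell+1$, so it is even. By Observation \ref{obs:basic}(a), it suffices to find $K+1$ columns with constant entrywise product, and $K+1$ such rows, and to move them into the border.

Take the three columns $z_t$ on the right, and the six columns $(i_t,0),(i_t,t)$ on the left. In a row $(i_t,x)$ of either half, the three have product $-H_{xt}$ and the six have product $H_{xt}$. In every other row these products are $-1$ and $1$. So the nine columns have product $-\one$. Add quadruples of columns $(j,4a),\dots,(j,4a+3)$ with $j\notin\{i_1,i_2,i_3\}$, each of product $\one$, until there are $K+1$.

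Take the rows $(0,1),(0,2),(0,3),(1,1)$ of the upper half and the row $(1,1)$ of the lower half. By our choice of the signs $C_{0j}$, their product is $-\one$. Add quadruples of upper rows $(2,4a),\dots,(2,4a+3)$ with $a\ge1$, until there are $K+1$.
\end{proof}

\section{Results for all odd orders}\label{sec:all}

One round of the construction reaches a single residue class modulo $2K$. But its output has even submatrices of many orders, and choosing one as a new core lets us change the class.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for all odd $n$,
\[
\frac{\md(n)}{n^{n/2}}=
\begin{cases}
\sqrt{2/e}+O(n^{-c})&\text{if }n\equiv1\pmod4,\\[2pt]
2\cdot11^3\,7^{-7/2}e^{-3/2}+O(n^{-c})&\text{if }n\equiv3\pmod4.
\end{cases}
\]
Equivalently, $\md(n)=(1-O(n^{-c}))B(n)$ in the first case, and $\md(n)=(1-O(n^{-c}))E(n)$ in the second.
\end{thm}

\begin{proof}
Let $n$ be large and $K=K(n)$. Put $(\tau,s_0)=(\tau_1,K+1)$ if $n\equiv1\pmod4$, and $(\tau,s_0)=(\tau_3,3)$ otherwise. By \eqref{eqn:upper} and Lemma \ref{lem:det}, we need only a sign matrix of order $n$ with $\delta_\tau=O(n^{-c})$.

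Linnik's theorem \cite{Li} gives an absolute $A$ such that every reduced class modulo $D\ge2$ contains a prime at most $D^A$. It follows that for $x\ge4K$, every odd class modulo $4K$ contains a prime in $[x,(4x)^A]$. To see this, let $D$ be the power of two in $[2x,4x)$, and represent the class by an integer in $[D/2,D)$.

Put $\beta=\gamma/(5A)$, and choose a prime
\[
p\equiv s_0-n-1\pmod{4K},\qquad n^\beta\le p\le n^{\gamma/4}.
\]
Then $p\equiv3\pmod4$, so $p+1$ is a Hadamard order \cite{P}. Choose $t\equiv n\pmod{2K}$ with $t=p^{0.3}+O(K)$, and set $n_1=p+1+t$. Then $n_1\equiv s_0\pmod{2K}$, and $K(n_1)$ divides $K$.

If $n\equiv3\pmod4$, let $G_0$ be the matrix of Proposition \ref{prop:seed3}; note that $28$ is a Hadamard order. If $n\equiv1\pmod4$, choose a prime $\ell\equiv-1\pmod{4K}$ between $n^{\beta\gamma/(8A)}$ and $n^{\beta\gamma/7}$. Both $(\ell+1)/4$ and $2\ell(\ell+1)-K$ are Hadamard orders by Lemma \ref{lem:K}. Let $G_0$ be the matrix of Proposition \ref{prop:seed1}. In either case $G_0$ is admissible for $n_1$, and $\delta_\tau(G_0)$ is bounded by a fixed negative power of $n$.

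By Theorem \ref{thm:construction}, $\Gamma_{n_1}(G_0)$ has an even submatrix of order $n_1-t=p+1$. Make it the core of a bordered matrix $G_1$ with border $t$. This changes $\delta_\tau$ by $O(t/\sqrt p)=O(p^{-0.2})$. Since $t\equiv n\pmod{2K}$, the matrix $G_1$ is admissible for $n$. A second application of Theorem \ref{thm:construction} gives
\[
\delta_\tau\big(\Gamma_n(G_1)\big)\le\delta_\tau(G_0)+O\big(n_1^{-\gamma/2}+p^{-0.2}+n^{-\gamma/2}\big)=O(n^{-c}).\qedhere
\]
\end{proof}

\begin{remark}
The leading constants in Theorem \ref{thm:main} are exact, but our exponent $c$ is very small, and we do not determine the true size of the error term. The construction needs $n$ to be very large, so it does not affect the numerical records in \cite{OS}.
\end{remark}

\begin{thebibliography}{EKLO}

\bibitem[Ba]{Ba} G. Barba, \emph{Intorno al teorema di Hadamard sui determinanti a valore massimo}, Giorn. Mat. Battaglini 71 (1933), 70--86.

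\bibitem[BO]{BO} R. P. Brent and J. H. Osborn, \emph{General lower bounds on maximal determinants of binary matrices}, Electron. J. Combin. 20(2) (2013), P15.

\bibitem[BOS]{BOS} R. P. Brent, J. H. Osborn and W. D. Smith, \emph{Lower bounds on maximal determinants of $\pm1$ matrices via the probabilistic method}, arXiv:1211.3248.

\bibitem[Br]{Br} A. E. Brouwer, \emph{An infinite series of symmetric designs}, Report ZW 202/83, Mathematisch Centrum, Amsterdam, 1983.

\bibitem[BEHO]{BEHO} P. Browne, R. Egan, F. Hegarty and P. \'O Cath\'ain, \emph{A survey of the Hadamard maximal determinant problem}, Electron. J. Combin. 28(4) (2021), P4.41.

\bibitem[C1]{C1} R. Craigen, \emph{Constructing weighing matrices by the method of weaving}, J. Combin. Des. 3 (1995), 1--13.

\bibitem[C2]{C2} R. Craigen, \emph{Signed groups, sequences, and the asymptotic existence of Hadamard matrices}, J. Combin. Theory Ser. A 71 (1995), 241--254.

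\bibitem[Di]{Di} J. F. Dillon, \emph{Elementary Hadamard difference sets}, Ph.D. thesis, University of Maryland, 1974.

\bibitem[Dt]{Dt} P. Di\c{t}\u{a}, \emph{Some results on the parametrization of complex Hadamard matrices}, J. Phys. A 37 (2004), 5355--5374.

\bibitem[EKLO]{EKLO} R. Egan, I. S. Kotsireas, S. London and P. \'O Cath\'ain, \emph{Recent progress in the construction of Hadamard matrices}, arXiv:2610.27175.

\bibitem[E]{E} H. Ehlich, \emph{Determinantenabsch\"atzung f\"ur bin\"are Matrizen mit $n\equiv3 \bmod 4$}, Math. Z. 84 (1964), 438--447.

\bibitem[FK]{FK} N. Farmakis and S. Kounias, \emph{The excess of Hadamard matrices and optimal designs}, Discrete Math. 67 (1987), 165--176.

\bibitem[GR]{GR} A. Granville and O. Ramar\'e, \emph{Explicit bounds on exponential sums and the scarcity of squarefree binomial coefficients}, Mathematika 43 (1996), 73--107.

\bibitem[Hu]{Hu} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. 15 (1972), 164--170.

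\bibitem[Li]{Li} Yu. V. Linnik, \emph{On the least prime in an arithmetic progression I, II}, Mat. Sbornik 15 (1944), 139--178, 347--368.

\bibitem[Mc]{Mc} R. L. McFarland, \emph{A family of difference sets in non-cyclic groups}, J. Combin. Theory Ser. A 15 (1973), 1--10.

\bibitem[Mi]{Mi} L. Mirsky, \emph{Symmetric gauge functions and unitarily invariant norms}, Quart. J. Math. 11 (1960), 50--59.

\bibitem[OS]{OS} W. P. Orrick and B. Solomon, \emph{Large-determinant sign matrices of order $4k+1$}, arXiv:math/0311292.

\bibitem[P]{P} R. E. A. C. Paley, \emph{On orthogonal matrices}, J. Math. Phys. 12 (1933), 311--320.

\bibitem[T]{T} R. J. Turyn, \emph{Hadamard matrices, Baumert--Hall units, four-symbol sequences, pulse compression, and surface wave encodings}, J. Combin. Theory Ser. A 16 (1974), 313--333.

\bibitem[Y]{Y} C. Young, \emph{An asymptotic form of the Hadamard conjecture}, arXiv:2612.12372.

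\end{thebibliography}

\end{document}
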